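# Instantons on ALG Spaces: Nahm Transform, Completeness, and Isometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a four-dimensional moduli space of parabolic Higgs bundles on the sphere, of type $\tilde D_4$, $\tilde E_6$, $\tilde E_7$ or $\tilde E_8$. It is an ALG gravitational instanton. We construct a Nahm transform on $X$ and prove that the finite action unitary instantons on $X$ correspond bijectively to the wild harmonic bundles on the sphere, once an explicit tautological family is removed from each side. Nothing is assumed about holonomy or decay at infinity.

We also prove that the transform preserves the hyperkähler metrics of the moduli spaces, up to the factor $2\pi$.

## 1 Introduction

Instantons on a noncompact hyperkähler four-manifold can often be traded for data in lower dimension. On $\mathbb R^4$ [ADHM] and on ALE spaces [KN] the data are matrices. On ALF spaces they are Cherkis's bow solutions [Ch], which satisfy ordinary differential equations. For multi-Taub-NUT spaces and generic asymptotic holonomy, Cherkis, Larraín-Hubach and Stern [CLS] proved that the bow construction is bijective and isometric.

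The next class consists of the ALG spaces, which have quadratic volume growth. Here the data should solve Hitchin's equations on a curve. For the flat space $\mathbb C\times T^2$ this was established by Jardim [Ja] and Biquard and Jardim [BJ] in rank two, and by Mochizuki [Mo2] for all instantons of finite action. Curved ALG spaces arise as moduli spaces of Higgs bundles [CK, Bo, FMSW1]; the question of which ones arise this way is studied in [FMSW2, Cao]. On such a moduli space, index bundles of Dirac–Higgs operators are known to be anti-self-dual [Hi, Bl]. We know of no completeness theorem on any curved ALG space.

We prove one for the four families of parabolic Higgs moduli spaces asymptotic to $(\mathbb C\times T^2)/\mathbb Z_n$, $n=2,3,4,6$. The universal bundle $R$ on $X\times\mathbb P^1$ gives a harmonic bundle $R_x$ for each $x\in X$ and an instanton $R_z$ for each $z\in\mathbb P^1$. It defines an Up transform (Def. 6) and a Down transform (Def. 12). Our main result (Thm. 17) says that these are mutually inverse bijections between

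- the irreducible finite action instantons on $X$, other than the summands of the bundles $R_z^*$, and
- the irreducible wild harmonic bundles on $\mathbb P^1$, other than the bundles $R_x$.

The ranks, the singular points and the orders of the poles are arbitrary. Apart from the exceptions, the second list does not depend on $X$. So all these ALG spaces carry essentially the same instantons (Cor. 18). The transform is also an isometry (Thm. 20). We do not treat the ALG and ALG$^*$ spaces that are moduli spaces of irregular Higgs bundles.

The plan of the proof, and the maps comparing an object with its double transform, come from Corrigan and Goddard [CG], Nakajima [Na1] and [CLS]. The identities in Lemmas 4 and 19 are curved versions of flat ones [CWS, Os, Ma, DHKM]. The main difference is that we never expand a solution near a singularity. Instead we prove an exact identity on bounded domains of $X$, which survives in the limit as an inequality. The absence of nonconstant bounded subharmonic functions on $X$ gives the opposite inequality, and equality forces completeness.

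Section 2 fixes conventions. Sections 3 and 4 construct the transforms, Section 5 proves that they are inverse, and Section 6 compares the metrics. Two results stated in Section 2 are proved in the appendices.

## 2 Setup

### 2.1 Harmonic Bundles

Let $\tilde Y$ be an elliptic curve with an automorphism of order $n\in\{2,3,4,6\}$ fixing the origin, and let $Y=\tilde Y/\mathbb Z_n\cong\mathbb P^1$. The branch points have orders $(2,2,2,2)$, $(3,3,3)$, $(4,4,2)$ or $(6,3,2)$, and $Y^\circ$ is their complement. We use the flat cone metric on $Y$. We write $w=w_0+iw_1$ for a flat coordinate, $\Delta_Y\ge0$ for the scalar Laplacian, and $\rho$ for the distance to the branch points.

The quaternions act on $S=\mathbb C^2$ by
$$e_0=1,\qquad e_1=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad e_2=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad e_3=e_1e_2 .$$
Indices $a,b,c,d$ run from $0$ to $3$, and $(j,k,l)$ denotes a cyclic permutation of $(1,2,3)$. An operator $Z=\sum e_b\otimes Z_b$ has *components* $Z_b$. We put $\operatorname{sc}Z=Z_0=\frac12\operatorname{tr}_SZ$ and $\bar Z=\sum\bar e_bZ_b$. Then
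$$\sum_a e_aZ\bar e_a=4\operatorname{sc}Z,\qquad \sum_a\bar e_aZ\bar e_a=-2\bar Z,\qquad \sum_a\bar e_a\operatorname{sc}(Ze_a)=Z. \tag{1}$$

A *harmonic bundle* is a Hermitian bundle $V$ of finite rank on the complement of a finite subset of $Y$, with a unitary connection and a Higgs field $\theta=\vartheta\,dw$ solving Hitchin's equations. Let $T_0,T_1$ be the covariant derivatives along $w_0,w_1$, and write $2\vartheta=-T_2+iT_3$ with $T_2,T_3$ anti-Hermitian. The equations read
$$[T_0,T_j]=[T_k,T_l]. \tag{2}$$
We identify harmonic bundles that are isomorphic outside a finite set. We call $V$ *wild* if the characteristic polynomial of $\theta$ has meromorphic coefficients on $Y$. This includes the tame case.

Let $(R,t_b)$ and $(V,T_b)$ be harmonic bundles. On sections of $\operatorname{Hom}(R,V)$ set
$$\delta_b\phi=T_b\phi-\phi t_b,\qquad \Delta=-\sum\delta_b^2,\qquad \mathcal D=\sum e_b\delta_b .$$
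By (2), $\mathcal D^\dagger\mathcal D=1_S\otimes\Delta$. We regard a value $(\alpha_1,\alpha_2)$ of $\mathcal D$ as the one-form $\alpha_1d\bar w+\alpha_2dw$. The two columns of $\frac12\mathcal D$ are then $\mathbb D''=\bar\partial+\theta$ and $\mathbb D'=\partial+\theta^\dagger$. A form is orthogonal to the image of either one exactly when it is closed for the other.

Let $\mathcal H(R,V)$ be the space of such forms with finite norm $\int|\alpha_1|^2+|\alpha_2|^2$. Let $\mathfrak g(R,V)$ be the closure of the compactly supported sections in the norm $\|\delta\phi\|_{L^2}+\|\phi\|_{L^2}$. By Kato's inequality, $\mathfrak g$ embeds compactly in $L^p$ for all $p<\infty$. Hence $\mathcal D:S\otimes\mathfrak g\to\mathcal H$ has closed range.

Points have zero capacity, which has three consequences:

- $\mathfrak g$ is unchanged if finitely many further points are removed;
- $\mathfrak g$ contains every bounded section with $\delta\phi\in L^2$;
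- for $\phi\in\mathfrak g$, the inequality $\Delta_Y|\phi|\le|\Delta\phi|$ holds weakly on all of $Y$.

A *harmonic deformation* of $V$ is a square integrable anti-Hermitian variation $(a_b)$ of $(T_b)$ with $\sum\bar e_be_c\,\delta_ba_c=0$. This equation combines the linearization of (2) with the Coulomb condition. The squared norm is $\sum\int_Y|a_b|^2$, and the quaternions act by right multiplication on $\mathbf a=\sum e_ba_b$.

### 2.2 The ALG Spaces

At each branch point, of order $m$ say, fix $m$ distinct parabolic weights in $[0,1)$ and $m$ complex residues. Consider the rank $n$ tame harmonic bundles on $Y^\circ$ in which each weight occurs with multiplicity $n/m$, and the residue acts on the corresponding graded piece by the given scalar. We take the parameters to be generic, subject to the degree and trace conditions. Let $X$ be the moduli space. We use the following standard facts [Si, Ko, Na2, BB, Yo, Gr].

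**(X1)** $X$ is a connected hyperkähler four-manifold, obtained as a hyperkähler quotient. Its points are pairwise nonisomorphic irreducible harmonic bundles $(R_x,t_b)$. The tangent space $T_xX$ is the space of harmonic deformations of $R_x$. Thus $\operatorname{Ker}\mathcal D^\dagger\subset\mathcal H(R_x,R_x)$ has complex dimension two.

**(X2)** The Higgs fields satisfy $\det(\eta-\vartheta_x)=p(w,\eta)-q(x)$. Here $p$ is independent of $x$, and its coefficient of $\eta^{n-i}$ is $O(\rho^{-i})$. The Hitchin map $q:X\to\mathbb C$ is a proper elliptic fibration in one of the complex structures.

**(X3)** Around each branch point, the flat connection $\mathbb D'+\mathbb D''$ on $R_x$ has semisimple monodromy, in a conjugacy class independent of $x$. The flat sections of $\operatorname{End}R_x$ on a punctured neighbourhood are bounded.

We put $r=\max(|q|^{1/n},1)$.

### 2.3 Dirac Operators and Tautological Connections

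One branch point has order $n$, so its graded pieces are lines. Requiring gauge transformations to be trivial on one of these lines produces a universal bundle $R\to X\times Y^\circ$. The quotient construction gives it a connection $\nabla$ along $X$. We write $R_z$ for its restriction to $X\times\{z\}$.

We use orthonormal frames $\Theta_a=\Theta_0e_a$ on $X$, and we compute at a point where the frame is parallel. Anti-self-duality means $F_{0j}=F_{kl}$. The harmonic deformation representing $\Theta_a$ has components $h_{ab}=[\nabla_a,t_b]$. With $\mathbf h=\sum e_bh_{0b}$,
$$\sum_be_bh_{ab}=\mathbf he_a,\qquad \sum_b\delta_bh_{ab}=0,\qquad \sum_a\nabla_ah_{ab}=0. \tag{3}$$
The first two identities hold by definition. For the third, the derivative $\nabla_a\mathbf h$ is orthogonal to the tangent space, so its columns lie in the image of $\mathcal D$. Differentiating $\langle\mathcal D\phi,\mathbf h\rangle=0$ gives the $\operatorname{End}S$-valued identity
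$$\langle\mathcal D\phi,\nabla_a\mathbf h\rangle=-\langle[\mathbf he_a,\phi],\mathbf h\rangle,\qquad\phi\in\mathfrak g(R_x,R_x). \tag{4}$$
Multiply on the right by $e_a$ and sum. By (1), the right side becomes $-4\sum_b\langle[h_{0b},\phi],h_{0b}\rangle=0$.

The curvature of $R$ along $X$ lies in $\mathfrak g(R_x,R_x)$ and satisfies
$$\delta_bF_{ac}=\nabla_ch_{ab}-\nabla_ah_{cb},\qquad \Delta F_{ac}=-2\sum_b[h_{ab},h_{cb}]. \tag{5}$$
The last expression is anti-self-dual, so every $R_z$ is anti-self-dual (cf. [GN]).

The next proposition contains everything we need about the end of $X$. Its proof is in Appendix B.

**Proposition 1.**

(a) *$X$ is ALG, and $r$ is comparable to one plus the distance from a base point. Along any divergent sequence, $X$ subconverges to a flat product $\mathbb C\times\mathbb T$, and the fibres of $q$ converge to the torus $\mathbb T$.*

(b) *For some $\epsilon>0$ the function $\mathsf m(z)=\sup_{x\in X}|h(x,z)|$ is $O(\rho^{\epsilon-1})$. In particular $\mathsf m\in L^p(Y)$ for some $p>2$. On compact subsets of $Y^\circ$ and for large $r$, we have $|\vartheta_x|\le Cr$ and $|\vartheta_x^{-1}|\le C/r$, and the $w$-derivatives of $h$ grow at most polynomially in $r$.*

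(c) *$\sup_z|F_{R_z}|\le Cr^{-3/2}$.*

(d) *Along some divergent sequence of fibres, $R_w$ converges, for every $w\in\tilde Y$ over $Y^\circ$, to a sum of flat line bundles $\mathcal L_i(w)$ on $\mathbb T$. Each map $w\mapsto\mathcal L_i(w)$ is finite-to-one.*

By (c), interior elliptic estimates on $X$ hold uniformly in $z$. By (3), $\mathbf h$ satisfies a Dirac equation on $X$, so its derivatives along $X$ are $O(\mathsf m)$. In a radial gauge centred at $y\in X$ we therefore have
$$t(x)-t(y)=d\,h+O(d^2\mathsf m),\qquad d=\operatorname{dist}(x,y), \tag{6}$$
with $h$ a unit tangent vector at $y$. In such a gauge $\mathfrak g(R_x,V)$ is independent of $x$, and $\mathcal D$ depends smoothly on $x$.

Since $\mathsf m=O(\rho^{\epsilon-1})$, the connections $R_z$ converge modulo gauge as $z$ tends to a branch point. This defines $R_z$ for every $z\in Y$.

**Definition 2.** An *instanton* is a Hermitian bundle of finite rank on $X$ with a unitary connection whose curvature is anti-self-dual and square integrable. An irreducible instanton is *tautological* if it is a summand of $R_z^*$ for some $z\in Y$. A harmonic bundle is *admissible* if it has no summand isomorphic to any $R_x$.

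**Lemma 3.** *Let $M$ be $X$, or the complement of a finite set in $Y$. Suppose a function on $M$ is bounded outside a compact set, and its Laplacian is the sum of a function of one sign and a finite measure. Then its Laplacian has total integral zero. In particular, bounded harmonic sections of a Hilbert bundle with unitary connection on $X$ are parallel.*

*Proof.* It suffices to find compactly supported cutoffs increasing to $1$ whose Laplacians tend to zero in $L^1$. On $X$ take $\psi(\log|q|/L)$ with $\psi$ a fixed cutoff and $L\to\infty$. The function $\log|q|$ is harmonic and the fibres have constant area, so the Laplacian has $L^1$ norm $O(1/L)$. On $Y$ use the logarithm of a local coordinate in the same way. For the last assertion, apply the first to the squared norm of the section. ∎

There are two families of Dirac operators. The first is $\mathcal D_x$ on $\operatorname{Hom}(R_x,V)$. By (3),
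$$\nabla_a\mathcal D=He_a,\qquad H(s\otimes\phi)=-\sum e_bs\otimes\phi h_{0b}.$$

For the second, identify the trivial bundle $S^+$ with $X\times S^*$. The quaternions act on $S^*$ contragrediently, so the bilinear pairing satisfies $(e_as,s')=(s,\bar e_as')$. Clifford multiplication $S^+\to S^-$ has the form $c_a=c_0e_a$ with $c_0$ unitary. For an instanton $E$, let $D_z=\sum c_a\nabla_a$ on $S^+\otimes E\otimes R_z$. Then $D^\dagger D=\nabla^*\nabla$. Writing $\delta_b=[t_b,\cdot\,]$, we get from (1) and (3)
$$\delta_bD=-\sum_ac_ah_{ab}=\gamma^\dagger e_b,\qquad\gamma=\mathbf hc_0^\dagger .$$

One lemma, proved in Appendix A, covers both families. Let $\mathsf A$ and $\mathsf B$ be Hilbert bundles carrying four formally skew-adjoint operators $\mathsf T_a$, each a covariant derivative or an endomorphism. Put $\partial_a=[\mathsf T_a,\cdot\,]$. Let $\mathsf D:S\otimes\mathsf A\to\mathsf B$ be injective with closed range, and suppose
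$$\mathsf D^\dagger\mathsf D=1\otimes\mathsf G^{-1},\qquad\partial_a\mathsf D=\mathsf He_a,\qquad\sum(\partial_a\mathsf H)e_a=0 .$$
Adjoints are formal, so that $\mathsf G$ maps the dual of $\mathsf A$ to $\mathsf A$. Let $v$ be the inclusion of $\operatorname{Ker}\mathsf D^\dagger$ in $\mathsf B$. Equip this kernel with the operators $\hat{\mathsf T}_a=v^\dagger\mathsf T_av$, and set $\beta=\mathsf G\mathsf H^\dagger v$.

**Lemma 4.** *We have*
$$\partial_av=-\mathsf D\bar e_a\beta,\qquad\sum\bar e_a\partial_a\beta=0,\qquad-\sum\partial_a^2v=4\mathsf H\beta, \tag{7}$$
$$-\sum\partial_a^2\mathsf G=4\operatorname{tr}_S\beta\beta^\dagger, \tag{8}$$
$$[\hat{\mathsf T}_a,\hat{\mathsf T}_b]=v^\dagger[\mathsf T_a,\mathsf T_b]v+v^\dagger\mathsf H(e_a\bar e_b-e_b\bar e_a)\beta. \tag{9}$$
*In particular, if the $\mathsf T_a$ satisfy (2), then so do the $\hat{\mathsf T}_a$.*

By (3), the hypotheses hold for both families. We use the following notation.

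| | $\partial_a$ | $\mathsf D$ | $\mathsf G$ | $\mathsf H$ | $v$ | $\beta$ |
|---|---|---|---|---|---|---|
| Up | $\nabla_a$ | $\mathcal D_x$ | $f_x$ | $H$ | $v$ | $\beta$ |
| Down | $\delta_a$ | $D_z$ | $G_z$ | $\gamma^\dagger$ | $\iota$ | $\chi$ |

## 3 Up Transform

In this section $V$ is a harmonic bundle, not necessarily wild. A point of $Y^\circ$ at which $V$ is defined is called *regular*.

**Lemma 5.** *The following estimates hold uniformly for $x$ outside any neighbourhood of the finite set of points $x'$ such that $R_{x'}$ is a summand of $V$.*

(a) *$\|\phi\|_{L^p}\le C_p\|\delta\phi\|_{L^2}$ on $\mathfrak g(R_x,V)$. Thus $f_x=\Delta^{-1}$ exists.*

(b) *For a fixed regular point $z$, the kernel $g=f_x(\cdot,z)$ satisfies $|g|\le C(1+|\log\operatorname{dist}(\cdot,z)|)$, and $\delta g$ is bounded in $L^{3/2}$ near $z$.*

(c) *For a compact set $U$ of regular points and $\alpha\in\operatorname{Ker}\mathcal D_x^\dagger$, we have $\|\alpha\|_{L^2(U)}\le C\|\alpha\|/r$.*

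*Proof.* (a) For large $r$, Proposition 1(b) gives $|\delta\phi|\ge cr|\phi|$ on a fixed disc. The Kato and Sobolev inequalities then give the estimate. A nonzero solution of $\delta\phi=0$ embeds $R_x$ as a summand of $V$. So for bounded $r$ the estimate follows from the compactness of $\mathfrak g\subset L^2$.

(b) If $|\psi|\le1$, then $\phi=f\psi$ is bounded in $L^2$ and satisfies $\Delta_Y|\phi|\le1$. Hence $\phi$ is uniformly bounded. By duality $g$ is bounded in $L^1$, and $\Delta_Y|g|\le C\delta_z$ gives the pointwise bound. Summing the inequality $\int\eta^2|\delta g|^2\le4\int|d\eta|^2|g|^2$ over dyadic annuli gives the bound on $\delta g$.

(c) For large $r$, the Higgs field $\vartheta$ of $\operatorname{Hom}(R_x,V)$ has an inverse of size $O(1/r)$ near $U$. Since $\mathbb D''\alpha=0$, we have $\alpha=\mathbb D''\psi$ there, with $\psi=\vartheta^{-1}\alpha_2$. For a cutoff $\eta$, the identity $\langle\mathbb D''(\eta^2\psi),\alpha\rangle=0$ gives $\|\eta\alpha\|\le C\|\alpha\|/r$. ∎

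**Definition 6.** For admissible $V$, the *Up transform* $\operatorname{Up}(V)$ is the Hilbert bundle $\operatorname{Ker}\mathcal D_x^\dagger$ over $X$, with its induced connection.

It is anti-self-dual by Lemma 4. We shall compare $V$ with the excluded bundles $R_y$, for which we write $K_{xy}$ in place of $f_x$.

**Lemma 7.** *Let $V=R_y$ and $x\ne y$. Then $\operatorname{Ker}\mathcal D_x^\dagger=0$, and $K_{xy}$ is harmonic in $x$. As $x\to y$ in a radial gauge, $d^2K_{xy}$ converges, as an operator $\mathfrak g^*\to\mathfrak g$, to $\psi\mapsto(\int_Y\operatorname{tr}\psi)\,\mathrm{id}$.*

*Proof.* For $x=y$, both the kernel and the cokernel of $\mathcal D$ have dimension two. So the index vanishes for every $x$. For $x\neq y$ the kernel is zero, and hence so is the cokernel. Then $\beta=0$, and (8) shows that $K$ is harmonic.

Split $\mathfrak g=\mathbb C\,\mathrm{id}\oplus\mathfrak g'$. By (6), $\|\delta\,\mathrm{id}\|^2=d^2+O(d^3)$. Since $h$ is orthogonal to the image of $\delta$ at $y$, the cross terms $\langle\delta\,\mathrm{id},\delta\phi'\rangle$ are $O(d^2)\|\phi'\|_{\mathfrak g}$. On $\mathfrak g'$ the form $\|\delta\phi'\|^2$ is uniformly positive. Inverting this block matrix gives the limit. ∎

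Let $V$ be admissible and $E=\operatorname{Up}(V)$. At a regular point $z$, the values of $v$ and $\beta$ are linear maps $(E\otimes R_z)_x\to S\otimes V_z$. For $u\in V_z$ define a section $\Psi u$ of $S^-\otimes E\otimes R_z$ by
$$(s,c_0^\dagger\Psi u)=\pi^{-1}\beta^\dagger(s\otimes u),\qquad s\in S. \tag{10}$$
This does not depend on the frame.

**Proposition 8.** *$D_z^\dagger\Psi u=0$ and $\|\Psi u\|_{L^2(X)}=|u|$.*

*Proof.* The first assertion is the adjoint of the middle identity in (7).

Let $|u|=1$, and let $\{\varrho\}$ be a unitary basis of $R^*_{x,z}$. Put $g_\varrho=f_x(\cdot,z)(u\otimes\varrho)$. Using parallel transport along segments from $z$, define
$$F_u(x)=\sum_\varrho\lim_{z'\to z}\Big(\langle u\otimes\varrho,g_\varrho(z')\rangle+\frac1{2\pi}\log\operatorname{dist}(z,z')\Big).$$
The local expansion of the Green kernel depends smoothly on $x$. Its logarithmic coefficient is parallel transport up to $O(\operatorname{dist}(z,z'))$, and the covariant $x$-derivatives of that transport are $O(\operatorname{dist}(z,z'))$. So we may let $z'\to z$ in (8), which gives
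$$\nabla^*\nabla F_u=4\pi^2|\Psi u|^2 .$$

Fix $y\in X$ and a unit vector $u_0\in R_{y,z}$. Define $g^0_\varrho$ and $F_{u_0}$ in the same way from $K_{xy}$. By Lemma 7, $F_{u_0}$ is harmonic away from $y$ and is asymptotic to $d^{-2}$ at $y$. Hence $\nabla^*\nabla F_{u_0}=4\pi^2\delta_y$.

By Lemma 3, it remains to show that $F_u-F_{u_0}$ is bounded at infinity. Choose a smooth section $\Xi$ of $\operatorname{Hom}(R_y,V)$, supported near $z$, with $\Xi(z)=uu_0^\dagger$. Then
$$\Delta(\Xi g^0_\varrho-g_\varrho)=(\Delta\Xi)g_\varrho^0-2\sum(\delta_b\Xi)\,\delta_bg^0_\varrho=:\psi_\varrho .$$
Therefore $F_{u_0}-F_u=\sum_\varrho\int_Y\langle g_\varrho,\psi_\varrho\rangle$. Since $\Xi$ does not depend on $x$, this is bounded by Lemma 5(b). ∎

In particular $\operatorname{Up}(V)\neq0$ whenever $V\ne0$.

**Theorem 9.** *Let $V$ be admissible. Then $\operatorname{Up}(V)$ has finite rank if and only if $V$ is wild. In that case it is an instanton.*

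*Proof.* If $V$ is wild, so is $\operatorname{Hom}(R_x,V)$. The $L^2$ harmonic one-forms of a wild harmonic bundle on a punctured compact curve form a finite-dimensional space [Mo1, Ch. 8]; ramified singularities are handled by pulling back to a cover. So $E=\operatorname{Up}(V)$ has finite rank. By (9),
$$|F_E(x)|^2\le C\sup_z|F_{R_z}(x)|^2+C\int_Y\mathsf m(z)^2|\beta(x,z)|^2 .$$
The first term is integrable over $X$ by Proposition 1(a,c). By Proposition 8, the integral of the second is $C\pi^2\operatorname{rank}V\int_Y\mathsf m^2<\infty$.

Conversely, suppose $E$ has rank $N<\infty$. Consider the holomorphic endomorphism $Q=p(w,\vartheta_V)$ of $V$. By (X2), the Higgs field $\vartheta$ of $\operatorname{Hom}(R_x,V)$ is singular at $z$ exactly when $q(x)$ is an eigenvalue of $Q(z)$. For all but finitely many values of $q(x)$, these points $z_i$ are isolated. We claim that there are then at most $N$ of them.

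Near $z_i$ choose a holomorphic section $\sigma_i$ with $\sigma_i(z_i)\notin\operatorname{Im}\vartheta(z_i)$, and a cutoff $\eta_i$ with small support. The form $\alpha_i=\mathbb D''(\eta_i\vartheta^{-1}\sigma_i)$ equals $\sigma_i\,dw$ near $z_i$. It therefore extends to a smooth, compactly supported, $\mathbb D''$-closed form. Suppose a finite sum $\sum k_i\alpha_i$ is orthogonal to $E_x$. It is also orthogonal to the image of $\mathbb D'$, so it equals $\mathbb D''\phi$ for some $\phi\in\mathfrak g$. Near $z_i$ the section $\phi$ is holomorphic and $\vartheta\phi=k_i\sigma_i$. Hence $k_i=0$. The $\alpha_i$ thus have independent projections to $E_x$, which proves the claim.

Choose a nonexceptional value $q_0$ for which the number of points $z_i$ is largest. By Rouché's theorem, every value close to $q_0$ is an eigenvalue of $Q$ at some point near each $z_i$. By maximality it is an eigenvalue nowhere else. So the eigenvalues of $(Q-q_0)^{-1}$ are bounded near the punctures, and the characteristic polynomial of $Q$ is meromorphic. By (X2), the eigenvalues of $\vartheta_V$ grow at most like a power at each puncture. Thus $V$ is wild. ∎

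## 4 Down Transform

### 4.1 The Index Bundle

**Lemma 10.** *The curvature of an instanton $E$ tends to zero at infinity. On a finite cover of the end, the restrictions of $E$ to the fibres of $q$ converge modulo gauge to a single flat connection on $\mathbb T$.*

For $\mathbb C\times T^2$ this is contained in [Mo2].

*Proof.* By Proposition 1(a) and Uhlenbeck's regularity theorem, the curvature tends to zero with all its derivatives. Pass to a finite cover of the end on which the homology of the fibres has no monodromy. Its base is a half-cylinder $\mathcal Z$. Let $N=\operatorname{rank}E$.

Flat unitary connections on $\mathbb T$ form the space $\operatorname{Sym}^N\hat{\mathbb T}$, where $\hat{\mathbb T}$ is the dual torus. The traces of holonomy in finitely many homotopy classes give a continuous injection $g_0:\operatorname{Sym}^N\hat{\mathbb T}\to\mathbb C^M$. Define $g:\mathcal Z\to\mathbb C^M$ by the same traces for $E$, taken along straight loops in each fibre and averaged over the base point. The derivative of $g$ is bounded by the fibre integral of $|F_E|$. So $g$ has finite Dirichlet energy, which is a conformally invariant condition.

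On distant fibres $E$ is close to a flat bundle, so it is semistable of degree zero. Its Jordan–Hölder factors define a holomorphic section $\sigma$ of the family of $N$th symmetric powers of the Jacobians [FMW]. The moduli of the fibres stay in a compact set, so this family extends smoothly over the puncture, with central fibre $\operatorname{Sym}^N\hat{\mathbb T}$. By continuity, $g-g_0\circ\sigma\to0$.

We claim that $|d\sigma|\to0$ in the cylindrical metric. Otherwise, rescaling at points where $|d\sigma|$ is almost locally maximal gives conformal discs, moving to infinity, on which $\sigma$ converges to a nonconstant holomorphic map $\sigma_\infty$ into the central fibre. On these discs $g\to g_0\circ\sigma_\infty$ uniformly, while the energy of $g$ tends to zero. So $\sigma_\infty$ is constant, a contradiction.

The images of the circles of $\mathcal Z$ thus have diameter tending to zero. Take a coordinate ball centred at a limit point of $\sigma$. If $\sigma$ did not converge, there would be distant annuli mapped into this ball, with one boundary circle near the centre and the other a definite distance away. This is impossible, because a holomorphic function on an annulus has the same mean over all concentric circles. So $\sigma$ converges. ∎

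Each $E\otimes R_z$ is an instanton by Proposition 1(c). Let $\Lambda\subset Y^\circ$ be the set of $z$ for which its limiting flat connection has a trivial summand.

**Proposition 11.** *The set $\Lambda$ is finite. For $z\in Y^\circ\setminus\Lambda$, the operator $\nabla^*\nabla$ on $E\otimes R_z$ has a bounded inverse $G_z$, and the spaces $V_z=\operatorname{Ker}_{L^2}D_z^\dagger$ form a smooth bundle of finite rank. Their elements decay exponentially.*

*Proof.* By Lemma 10, we may compute the limit along the sequence in Proposition 1(d). So $z\in\Lambda$ only if, for a lift $w$ of $z$, some $\mathcal L_i(w)^{-1}$ is a summand of the limit of $E$. This leaves finitely many $z$.

For $z\notin\Lambda$, the Poincaré inequality on the fibres gives $\nabla^*\nabla\ge c>0$ outside a compact set. The same holds for $DD^\dagger$, since $S^-$ becomes trivial and the curvature terms tend to zero at infinity. A parallel $L^2$ section vanishes, so $G_z$ exists and $D_z$ is injective and Fredholm. Agmon's argument gives exponential decay of harmonic spinors and of the kernel of $G_z$. By Proposition 1(b), these estimates are locally uniform in $z$, and we may differentiate in $z$. ∎

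**Definition 12.** The *Down transform* $\operatorname{Down}(E)$ is the bundle $V$ over $Y^\circ\setminus\Lambda$ with the operators $T_b=\iota^\dagger t_b\iota$, where $\iota$ is the inclusion of $V_z$ in $L^2$.

By Lemma 4 it is a harmonic bundle.

### 4.2 The Comparison Map

Let $V=\operatorname{Down}(E)$, and recall that $\chi=G\gamma\iota$. For $y\in X$ define maps $\kappa(y),b(y):(E\otimes R_z)_y\to S\otimes V_z$ by
$$\kappa^\dagger(s\otimes u)=4\pi\,(s,(\chi u)(y)),\qquad b^\dagger(s\otimes u)=(s,c_0^\dagger u(y)). \tag{11}$$
As $z$ varies, they send $E_y$ to sections of $S\otimes\operatorname{Hom}(R_y,V)$.

**Proposition 13.** *The map $\kappa(y)$ takes values in $\mathcal H(R_y,V)$ and is smooth in $y$. The map $b(y)$ takes values in $S\otimes\mathfrak g(R_y,V)$. They satisfy*
$$\mathcal D^\dagger\kappa=0,\qquad\nabla_a\kappa=-\pi\mathcal D\bar e_ab,\qquad\nabla^*\nabla\kappa=4\pi Hb,\qquad\kappa^\dagger\kappa\le1. \tag{12}$$
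*Moreover $V$ is admissible, and $\kappa\neq0$ if $V\ne0$.*

*Proof.* We first check the three equations pointwise in $z$. The first is the adjoint of $\sum\bar e_c\delta_c\chi=0$, which is part of (7). The third is the adjoint of $\nabla^*\nabla\chi=\gamma\iota$. For the second, (7) gives $\delta_c\iota=-D\bar e_c\chi$. By (1) this implies
$$\sum_ce_cc_a^\dagger\,\delta_c\iota=-\sum_{c,d}e_c\bar e_ae_d\bar e_c\nabla_d\chi=-4\nabla_a\chi,$$
and we take adjoints.

To bound $\kappa$, let $\Omega\subset X$ be a smooth bounded domain. Lemma 4 applies to $D_z:H^1_0(\Omega)\to L^2(\Omega)$ for *every* $z\in Y^\circ$, the kernel of $D_z^\dagger$ now being infinite-dimensional. For $x\neq y$, equation (8) becomes
$$4\pi^2\Delta G^\Omega(y,x)=\Gamma^\Omega(y,x):=16\pi^2\operatorname{tr}_S\chi^\Omega(y)\chi^\Omega(x)^\dagger . \tag{13}$$
Both sides are sections of $\operatorname{Hom}(R_x,R_y)$ over $Y^\circ$, with coefficients in $\operatorname{Hom}(E_x,E_y)$.

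Elliptic estimates on $\Omega$ are uniform in $z$. They show that $G^\Omega(y,x)$ is bounded on $Y^\circ$ and that $\delta G^\Omega(y,x)=O(\mathsf m)$. Hence $G^\Omega(y,x)\in\mathfrak g$. They also show that $\Gamma^\Omega$ and its $x$-derivatives are $O(\mathsf m^2)$, including at $x=y$. Hence $\Gamma^\Omega(y,x)\in\mathfrak g^*$ is continuous in $x$. Now (13) reads $4\pi^2G^\Omega(y,x)=K_{xy}\Gamma^\Omega(y,x)$.

Multiply by $d^2$ and let $x\to y$. The left side tends to the identity. By Lemma 7 we obtain
$$\int_Y\operatorname{tr}_R\Gamma^\Omega(y,y)=1_{E_y}. \tag{14}$$

Let $\Omega$ exhaust $X$. For $z\notin\Lambda$ and $u\in V_z$, the sections $\chi^\Omega(u|_\Omega)=G^\Omega\gamma u$ converge to $\chi u$ in $L^2$, and so locally smoothly. Bessel's inequality for a unitary basis of $V_z$, followed by Fatou's lemma in $z$, turns (14) into $\kappa^\dagger\kappa\le1$.

Interior estimates show that $b(y)$ and its $y$-derivatives are bounded in $z$. Apply interior estimates to $\nabla^*\nabla\kappa=4\pi Hb$ and integrate over $z$. This shows that $\kappa$ is smooth with values in $\mathcal H$. The second equation of (12) then gives $\delta b\in L^2$, so $b\in S\otimes\mathfrak g$.

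Finally, suppose the component of $\kappa$ in a summand $V'$ of $V$ vanishes identically. The corresponding component $b'$ then satisfies $\delta b'(y)=0$ for all $y$. So $b'(y)=0$ unless $R_y$ is a summand of $V'$. The spinors in $V_z'$ therefore vanish outside a finite set, and $V'=0$. Taking $V'=V$ proves the last assertion. By Lemma 7, the component of $\kappa$ in a summand $R_x$ would vanish, so $V$ is admissible. ∎

## 5 Completeness and Uniqueness

### 5.1 The Tautological Instantons

Suppose $E$ has no tautological summand. Then $E\otimes R_z$ has no parallel section, for any $z\in Y$. Since $Y$ is compact, for each compact $B\subset X$ there is a constant $C$ with
$$\int_B|\sigma|^2\le C\int_X|\nabla\sigma|^2 \tag{15}$$
for all $z$ and all sections $\sigma$ of $E\otimes R_z$.

**Proposition 14.** *An irreducible instanton $E$ has $\operatorname{Down}(E)=0$ if and only if it is tautological.*

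*Proof.* Suppose $E$ is not tautological, and fix $x\ne y$. By (15) and interior estimates, $G_z^\Omega(y,x)$ is bounded uniformly in $z$ and in large $\Omega$. By (14) and the Cauchy–Schwarz inequality, $\Gamma^\Omega(y,x)$ is bounded in $L^1(Y)$. Pairing (13) with $G^\Omega(y,x)$ bounds $\|\delta G^\Omega(y,x)\|_{L^2}$. The limit $G(y,x)$ therefore lies in $\mathfrak g$. If $\operatorname{Down}(E)=0$, then (8) gives $\Delta G(y,x)=0$. Since $R_x\not\cong R_y$, this forces $G(y,x)=0$ for all $x\ne y$, which is absurd.

Conversely, let $\lambda\in Y^\circ$ and $z\neq\lambda$. The kernel $K_{xy}(z,\lambda)$ may be read as a map $(R_\lambda^*\otimes R_z)_x\to(R_\lambda^*\otimes R_z)_y$. By Lemma 7, it is $4\pi^2$ times a fundamental solution of $\nabla^*\nabla$ in $x$. By Lemma 5(b), it is bounded away from $x=y$, uniformly for $\lambda$ away from $z$. Passing to a limit gives such a kernel when $\lambda$ is a branch point as well.

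For $z$ outside the set $\Lambda$ of $R_\lambda^*$ there are no parallel sections. So Lemma 3 gives $K_{xy}(z,\lambda)=4\pi^2G_z(y,x)$. Thus $\Delta G=0$ for $z\ne\lambda$, and $\chi=0$ by (8). Proposition 13 gives $\operatorname{Down}(R_\lambda^*)=0$. ∎

### 5.2 Completeness

**Theorem 15.** *Let $E$ be an instanton with no tautological summand. Then $V=\operatorname{Down}(E)$ is admissible and wild, and $\kappa:E\to\operatorname{Up}(V)$ is a unitary isomorphism of bundles with connection.*

*Proof.* We may assume that $E$ is irreducible. By Propositions 13 and 14, $V$ is admissible and nonzero, and $\kappa\ne0$. Put $E'=\operatorname{Up}(V)$, which at this stage could have infinite rank.

By (12), $\kappa$ maps $E$ into $E'$, and $\nabla\kappa$ is orthogonal to $E'$. So $\kappa:E\to E'$ is parallel, and $\kappa^\dagger\kappa=k$ is a constant with $0<k\le1$. Write $E'=\kappa(E)\oplus E''$.

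Comparing $\nabla_a\kappa=-\pi\mathcal D\bar e_ab$ with $\nabla_av=-\mathcal D\bar e_a\beta$ gives $\beta\kappa=\pi b$. By (10) and (11), this says that $\kappa^\dagger\Psi u=u$ for $u\in V_z$. Let $\Psi''u$ be the component of $\Psi u$ in $E''$. Proposition 8 gives
$$|u|^2=\|\Psi u\|^2=k^{-1}|u|^2+\|\Psi''u\|^2 .$$
Hence $k=1$ and $\Psi''=0$.

Thus $\beta$ vanishes on $E''$. By (7), the inclusion $E''\subset\mathcal H$ is parallel. The connection on $\mathcal H$ acts pointwise in $z$, so parallel transport of $\alpha\in E''_x$ preserves $\|\alpha\|_{L^2(U)}$ for each compact set $U$ of regular points. Transporting $\alpha$ to infinity and using Lemma 5(c), we get $\alpha=0$. So $E''=0$. In particular $E'$ has finite rank, and $V$ is wild by Theorem 9. ∎

### 5.3 Uniqueness

**Theorem 16.** *Let $V$ be admissible and wild. Then $E=\operatorname{Up}(V)$ has no tautological summand, and $\Psi:V\to\operatorname{Down}(E)$ is an isomorphism of harmonic bundles.*

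*Proof.* By Theorem 9, $E$ is an instanton. Let $V'=\operatorname{Down}(E)$, with its maps $\kappa$ and $b$. By Proposition 8, $\Psi:V\to V'$ is a fibrewise isometric embedding outside a finite set. By definition, $\pi\Psi^\dagger b=\beta$. The components of the maps $b(y)$ span $V'_z$, so $\Psi$ is smooth.

The map $\Psi^\dagger$ does not depend on $y$, and it commutes with $H$. By (7) and (12), $\Psi^\dagger\kappa-v$ is a bounded harmonic section of $\operatorname{Hom}(E,\mathcal H(R,V))$. It is parallel by Lemma 3. By Lemma 5(c), its norm over any compact set of regular points tends to zero at infinity. Hence
$$\Psi^\dagger\kappa=v. \tag{16}$$

Differentiating (16) gives $\Psi^\dagger\mathcal D\bar e_ab=\mathcal D\bar e_a\Psi^\dagger b$ for all $a$. So each $\delta_c\Psi^\dagger$ annihilates the components of $b$, and therefore vanishes. Thus $V'=V\oplus V''$ as harmonic bundles.

Write $E=E_0\oplus E_1$, where $E_1$ is the sum of the tautological summands. By Proposition 14 and Theorem 15,
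$$E_0\cong\operatorname{Up}(V')=E\oplus\operatorname{Up}(V'').$$
Counting ranks gives $E_1=0$ and $\operatorname{Up}(V'')=0$. By Proposition 8, $V''=0$. ∎

Both transforms preserve direct sums. Theorems 9, 15 and 16 therefore give the main result.

**Theorem 17.** *The Up and Down transforms are mutually inverse bijections between the isomorphism classes of admissible wild harmonic bundles on $\mathbb P^1$ and the gauge equivalence classes of finite action instantons on $X$ with no tautological summand. They preserve irreducibility. Every instanton on $X$ is, in a unique way up to isomorphism, the sum of an Up transform and finitely many tautological instantons.*

**Corollary 18.**

(a) *Every irreducible meromorphic connection on $\mathbb P^1$ determines either a point of $X$ or an irreducible instanton on $X$.*

(b) *Let $X'$ be another space as in Section 2.2, of any of the four types. Identify the two spheres conformally, and suppose no harmonic bundle belongs to both $X$ and $X'$. Then $\operatorname{Up}_{X'}\circ\operatorname{Down}_X$ is a bijection from the irreducible nontautological instantons on $X$ outside $\operatorname{Up}_X(X')$ to those on $X'$ outside $\operatorname{Up}_{X'}(X)$.*

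*Proof.* An irreducible meromorphic connection has a canonical wild harmonic metric [Sa, Mo1], which gives (a). Hitchin's equations are conformally invariant, which gives (b). ∎

## 6 Isometry

### 6.1 Variation of the Transforms

Return to the setting of Lemma 4, and assume that $\operatorname{Ker}\mathsf D^\dagger$ is finite-dimensional. Let $\mathbf a:S\otimes\mathsf A\to\mathsf B$ be bounded, with $\partial_c\mathbf a=0$. Suppose that $\mathsf D^\dagger\mathbf a$ and $\mathsf H^\dagger\mathbf a$ have Hermitian components. Vary $\mathsf D$ in the direction $\mathbf a$, in the gauge $v^\dagger\dot v=0$. Then $\dot v=-\mathsf D\mathsf G\mathbf a^\dagger v$, and the variation of $\hat{\mathsf T}_c$ is
$$\hat a_c=B_c-B_c^\dagger,\qquad B_c=v^\dagger\mathbf a\bar e_c\beta. \tag{17}$$

**Lemma 19.** *Suppose the $\mathsf T_a$ satisfy (2). The map $\mathbf a\mapsto\sum e_c\hat a_c$ commutes with right multiplication by quaternions, and $\sum\bar e_be_c\partial_b\hat a_c=0$. With $\tau=\operatorname{tr}v^\dagger\mathbf a\mathsf G\mathbf a^\dagger v$,*
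$$\sum|\hat a_c|^2=4\operatorname{tr}\beta^\dagger\operatorname{sc}(\mathbf a^\dagger\mathbf a)\beta-\tfrac12\sum\partial_c^2\tau. \tag{18}$$

*Proof.* Quaternionic linearity is clear from (17). To first order the varied operator $\mathsf D^\dagger\mathsf D$ still commutes with the quaternions. So, by (9), $\hat a$ solves the linearization of (2). This is the imaginary part of the asserted equation. Applying it to $\mathbf ae_1$ gives the scalar part.

Put $\mu=\mathbf a^\dagger v$, $\alpha=\mathsf G\mu$, $Z=\mathsf D^\dagger\mathsf H$, $N=\mathsf D^\dagger\mathbf a$ and $M=\mathsf H^\dagger vv^\dagger\mathbf a$. Then $B_c=\mu^\dagger\bar e_c\beta=\alpha^\dagger\bar e_c\mathsf H^\dagger v$. By (1),
$$\sum|\hat a_c|^2=8\operatorname{tr}\beta^\dagger\operatorname{sc}(\mu\mu^\dagger)\beta+4\operatorname{Re}\operatorname{tr}\alpha^\dagger\bar M\beta .$$
By (7), $\partial_c\mu=-\bar N\bar e_c\beta$. The components of $Z$ are Hermitian (Appendix A). From $1-vv^\dagger=\mathsf D\mathsf G\mathsf D^\dagger$ we get
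$$\sum N_b\mathsf GN_b=\operatorname{sc}(\mathbf a^\dagger\mathbf a-\mu\mu^\dagger),\qquad\sum\bar e_de_b\,Z_b\mathsf GN_d=\mathbf a^\dagger\mathsf H-\bar M .$$
Using (7), (8) and (20), the four terms of $\sum\partial_c^2\operatorname{tr}\mu^\dagger\mathsf G\mu$ are
$$\begin{aligned}
2\operatorname{Re}\textstyle\sum\operatorname{tr}\alpha^\dagger\partial_c^2\mu&=-8\operatorname{Re}\operatorname{tr}\alpha^\dagger\mathbf a^\dagger\mathsf H\beta,\\
4\operatorname{Re}\textstyle\sum\operatorname{tr}\mu^\dagger(\partial_c\mathsf G)\partial_c\mu&=8\operatorname{Re}\operatorname{tr}\alpha^\dagger(\mathbf a^\dagger\mathsf H-\bar M)\beta,\\
2\textstyle\sum\operatorname{tr}(\partial_c\mu)^\dagger\mathsf G\,\partial_c\mu&=8\operatorname{tr}\beta^\dagger\operatorname{sc}(\mathbf a^\dagger\mathbf a-\mu\mu^\dagger)\beta,\\
\textstyle\sum\operatorname{tr}\mu^\dagger(\partial_c^2\mathsf G)\mu&=-8\operatorname{tr}\beta^\dagger\operatorname{sc}(\mu\mu^\dagger)\beta .
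\end{aligned}$$
Their sum is $8\operatorname{tr}\beta^\dagger\operatorname{sc}(\mathbf a^\dagger\mathbf a)\beta-2\sum|\hat a_c|^2$. ∎

A *harmonic deformation* of an instanton is an anti-Hermitian one-form $A$ with $d_\nabla^+A=0$ and $d_\nabla^*A=0$. The lemma applies to the Up transform when $a$ is a harmonic deformation of $V$ lying in some $L^p$ with $p>2$. It applies to the Down transform, with $\mathbf a=\sum c_aA_a$, when $A$ is a bounded harmonic deformation of $E$. In each case the harmonic equation says that $\mathsf D^\dagger\mathbf a$ has Hermitian components. The components of $\mathsf H^\dagger\mathbf a$ are Hermitian because they are sums of products of two commuting anti-Hermitian operators.

### 6.2 Comparison of the Metrics

**Theorem 20.** *Let $V$ be admissible and wild, and let $E=\operatorname{Up}(V)$. Suppose the harmonic deformations of $V$ lie in $L^p$ for some $p>2$. The differential $a\mapsto\hat a$ of the Up transform is quaternion-linear, takes harmonic deformations of $V$ to harmonic deformations of $E$, and satisfies*
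$$\|\hat a\|_{L^2(X)}=2\pi\|a\|_{L^2(Y)}. \tag{19}$$
*Its image contains every harmonic deformation of $E$ that is $O(r^{-1-\epsilon})$ for some $\epsilon>0$.*

The hypothesis holds on the hyperkähler moduli spaces of Biquard and Boalch with semisimple polar parts, whose tangent vectors decay in a weighted sense [BB]. So the Up transform realizes the admissible locus of each such space over $\mathbb P^1$ as a moduli space of instantons on $X$, with its $L^2$ metric. This applies in particular to the ALG space $X'$ of Corollary 18.

*Proof.* By Lemma 5(a), the operators $\mathbf af_x\mathbf a^\dagger$ are uniformly bounded. So $\tau$ is bounded on $X$. By Proposition 8,
$$\int_X4\operatorname{tr}\beta^\dagger\operatorname{sc}(\mathbf a^\dagger\mathbf a)\beta=4\sum_b\int_Y\int_X|a_b\beta|^2=4\pi^2\|a\|^2 .$$
Now (18) and Lemma 3 give (19).

Let $A=O(r^{-1-\epsilon})$ be a harmonic deformation of $E$. Let $\hat A$ be the resulting variation of $V=\operatorname{Down}(E)$. Hardy's inequality and (15) give $\int|A|^2|\sigma|^2\le C\int|\nabla\sigma|^2$, uniformly in $z$. So the function $\tau$ for the Down transform is bounded on $Y^\circ\setminus\Lambda$. Since $\kappa^\dagger\kappa=1$, equation (18) and Lemma 3 give
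$$\|\hat A\|^2=4\sum_c\int_Y\int_X|A_c\chi|^2=\frac1{4\pi^2}\|A\|^2 .$$
Thus $\hat A$ is a harmonic deformation of $V$.

As in [BvB, CLS], the two differentials are adjoint up to a constant. Indeed, under the identification $\Psi$ we have $v=\kappa$ and $\beta=\pi b$. Substituting (11) into (17) shows that both $\langle\hat a,A\rangle$ and $4\pi^2\langle a,\hat A\rangle$ equal
$$-8\pi^2\operatorname{Re}\int_Y\sum_{b,d}\operatorname{tr}\big(a_b\,\iota^\dagger c_dA_d\bar e_b\chi\big).$$
The underlying double integral converges absolutely by the two preceding computations. Taking $a=\hat A$, we find
$$\|\hat a-A\|^2=4\pi^2\|a\|^2-8\pi^2\|a\|^2+\|A\|^2=0.\qquad∎$$

## Appendices

### A. Proof of Lemma 4

Put $Z=\mathsf D^\dagger\mathsf H$. The operator $\partial_a\mathsf G^{-1}=Ze_a+(Ze_a)^\dagger$ commutes with the quaternions for every $a$. Hence the components of $Z$ are Hermitian, $Z^\dagger=\bar Z$, and
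$$\partial_a\mathsf G=-2\,\mathsf G\operatorname{sc}(Ze_a)\,\mathsf G. \tag{20}$$

We have $v^\dagger\partial_av=0$, so $\partial_av$ lies in the image of $\mathsf D$. Differentiating $\mathsf D^\dagger v=0$ gives the first identity of (7).

Next, expand $\partial_a\beta=(\partial_a\mathsf G)\mathsf H^\dagger v+\mathsf G(\partial_a\mathsf H^\dagger)v+\mathsf G\mathsf H^\dagger\partial_av$. By (1),
$$\sum\bar e_a\partial_a\beta=-2\mathsf GZ\beta+0-\mathsf G\sum\bar e_a\bar Z\bar e_a\beta=0 .$$
This is the second identity. Differentiating the first and using the second gives the third.

Since $\sum\partial_a^2\mathsf D=0$, we have $\sum\partial_a^2\mathsf G^{-1}=8\operatorname{sc}(\mathsf H^\dagger\mathsf H)$. Therefore
$$-\sum\partial_a^2\mathsf G=8\,\mathsf G\Big(\operatorname{sc}(\mathsf H^\dagger\mathsf H)-\sum Z_b\mathsf GZ_b\Big)\mathsf G=8\,\mathsf G\operatorname{sc}\big(\mathsf H^\dagger(1-\mathsf D\mathsf G\mathsf D^\dagger)\mathsf H\big)\mathsf G,$$
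which is (8).

Equation (9) is the Gauss equation, since $(\partial_av)^\dagger\partial_bv=v^\dagger\mathsf He_a\bar e_b\beta$. Finally, $e_a\bar e_b-e_b\bar e_a$ equals $-2e_j$ both for $(a,b)=(0,j)$ and for $(a,b)=(k,l)$. ∎

### B. Asymptotics of the Tautological Bundle

We prove Proposition 1. For finer asymptotics of the metric in rank two, see [FMSW1]. We assume that $r$ is large. For bounded $r$, the bounds in (b) and (c) follow from Steps 2 and 4, with (22) supplied by compactness.

We work with $\mathbb Z_n$-invariant objects on $\tilde Y$. Choose $\xi$ with $\xi^n=q$, and let $\omega=e^{2\pi i/n}$. By (X2), the eigenvalues of $\vartheta$ are $O(r+1/\rho)$. Outside the *core* $\{r\rho\le C_0\}$, with $C_0$ large, they equal $\omega^i\xi+O(1/\rho)$. Let $\pi_i$ be the corresponding spectral projections.

We use two estimates of Simpson and Mochizuki for a harmonic bundle on the unit disc [Si], [Mo3, Sec. 2]. If the eigenvalues are $O(L)$ with $L\ge1$, then $|\vartheta|\le CL$ on the half disc. If, in addition, they stay close to $n$ points at mutual distance comparable to $L$, then $|\pi_i-\pi_i^\dagger|+|\nabla\pi_i|\le Ce^{-cL}$ there. Rescaling discs of radius comparable to $\rho$ gives
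$$|\vartheta|\le C(r+1/\rho),\qquad|\pi_i-\pi_i^\dagger|+r^{-1}|\delta\pi_i|\le Ce^{-cr\rho}, \tag{21}$$
the second estimate holding outside the core. So $R_x$ has bounded geometry at the scale $\min(\rho,1/r)$. On compact subsets of $Y^\circ$ we also have $|\det\vartheta|\ge cr^n$, which gives $|\vartheta^{-1}|\le C/r$.

**Step 1: Tangent vectors.** For $\phi\in\mathfrak g(R_x,R_x)$, put $\phi^\perp=\phi-\sum\pi_i\phi\pi_i$ outside the core. Then $|\phi^\perp|\le C|\delta\phi|/r$. Since $\delta\pi_i=(\delta\pi_i)^\perp$, we also have $|d\operatorname{tr}(\pi_i\phi)|\le C|\delta\phi|$.

The functions $\operatorname{tr}(\pi_i\phi)$ are translates of one another under $\mathbb Z_n$. Away from fixed discs about the fixed points, they are therefore all close in $L^2$ to one constant $\lambda$. The Kato and Sobolev inequalities give
$$\|\phi-\lambda\|_{L^p}\le C_p\|\delta\phi\|_{L^2},\qquad p<\infty. \tag{22}$$

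Let $\Phi=\sum\omega^i\pi_i$. Let $\eta$ be a cutoff that vanishes on the core and equals $1$ where $r\rho\ge2C_0$. Integrating by parts,
$$\Big|\int\eta\operatorname{tr}(\Phi\,\delta_b\phi)\Big|\le\int|d\eta|\,|\operatorname{tr}(\Phi\phi)|+C\int\eta\,|\delta\Phi|\,|\phi^\perp| .$$
The second term is $O(\|\delta\phi\|/r)$ by (21). The function $\operatorname{tr}(\Phi\phi)$ transforms by a faithful character of $\mathbb Z_n$, so it has mean zero on circles about the fixed points. The Poincaré inequality on the support of $d\eta$ shows that the first term is $O(\|\delta\phi\|/r)$ too.

Hence $\eta\Phi\,dw$ and $\eta\Phi^\dagger d\bar w$ lie within $O(1/r)$ of $\operatorname{Ker}\mathcal D^\dagger$. That space is two-dimensional. So each of its unit vectors has the form
$$\alpha=\eta\,(k_1\Phi\,dw+k_2\Phi^\dagger d\bar w)+O_{L^2}(1/r), \tag{23}$$
where $|k_1|^2+|k_2|^2$ tends to a positive constant.

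**Step 2: Pointwise bounds.** By (23), $\alpha$ has $L^2$ norm $O(1/r)$ on each disc of radius comparable to $1/r$, including the core. Elliptic estimates give $|\alpha|\le C$ outside the core, and polynomial bounds on its derivatives.

Regard a component of the core in $Y^\circ$ as a half-cylinder, with coordinate $\ell=-\log(r\rho)$. The form $\alpha$ is closed and coclosed for the flat connection $\mathbb D=\mathbb D'+\mathbb D''$. For a flat section $\sigma$ of $\operatorname{End}R_x$, the circle integrals of $\operatorname{tr}(\sigma\alpha)$ and of $\langle\sigma,*\alpha\rangle$ are independent of $\ell$. By (X3) they are square integrable in $\ell$, so both vanish. The vanishing of the first shows that $\alpha=\mathbb D\phi$ on the half-cylinder.

For a compactly supported cutoff $\psi(\ell)$ we then have
$$\int\psi|\alpha|^2=-\int\langle\phi\,d\psi,\alpha\rangle .$$
The vanishing of the second integral lets us change $\phi$ by a separate flat section on each of the two unit annuli supporting $d\psi$.

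By (21), the restrictions of $\mathbb D$ to unit annuli form a precompact family. Semisimple conjugacy classes are closed, so all its limits have the same monodromy, and hence the same number of flat sections. Therefore $\inf_\sigma\|\phi-\sigma\|\le C\|\mathbb D\phi\|$ on each annulus, with $C$ uniform.

Let $\mathcal E(L)=\int_{\ell\ge L}|\alpha|^2$. Sending the far annulus to infinity gives $\mathcal E(L+1)\le C(\mathcal E(L)-\mathcal E(L+1))$. So $\mathcal E$ decays exponentially at a uniform rate. Elliptic estimates yield
$$|\alpha|\le C\big(1+(r\rho)^{\epsilon-1}\big) \tag{24}$$
for some $\epsilon\in(0,1)$. The columns of $\mathbf h$ lie in $\operatorname{Ker}\mathcal D^\dagger$, so this proves (b).

**Step 3: Commutators.** Outside the core, $\alpha^\perp$ is $\mathbb D''$-closed. So $\alpha^\perp=\mathbb D''\psi$, where $\psi=(\operatorname{ad}\vartheta)^{-1}\alpha_2^\perp$ satisfies $|\psi|\le C|\alpha^\perp|/r$. Put $W=\eta e^{c'r\rho}$ with $c'$ small, and expand $\langle\mathbb D''(W^2\psi),\alpha\rangle=0$. By (21), the diagonal and off-diagonal parts are orthogonal up to a factor $O(e^{-cr\rho})$. Absorbing the term containing $c'$ gives
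$$\|W\alpha^\perp\|\le C\|e^{-cr\rho/2}\alpha\|\le C/r .$$
Hence $\int\eta|\alpha^\perp|\le Cr^{-2}$.

Diagonal endomorphisms commute. Fix $p\in(1,\frac43]$ with $p(1-\epsilon)<1$. Together with (24), the last bound gives
$$\|[h_{ab},h_{cd}]\|_{L^p}\le Cr^{-2/p}\le Cr^{-3/2}. \tag{25}$$

**Step 4: Curvature.** By (4), (22) and (25), $\|\nabla h\|_{L^2}\le Cr^{-3/2}$. By (5) and (22), there is a constant $\lambda$ with $\|F_{ac}-\lambda\|_{L^2}\le Cr^{-3/2}$. Also $\Delta_Y|F_{ac}-\lambda|\le|\Delta F_{ac}|$, and the right side is $O(r^{-3/2})$ in $L^p$. So $\sup|F_{ac}-\lambda|\le Cr^{-3/2}$. The curvature vanishes on the line used to normalize $R$, so $|\lambda|\le Cr^{-3/2}$ as well. This proves (c).

The Gauss equation for $TX$, as a subbundle of the bundle of all $L^2$ variations of $R_x$, now gives
$$|\mathrm{Rm}|\le C\|\nabla h\|^2+C\sup|F|\,\|[h,h]\|_{L^1}\le Cr^{-3}.$$

**Step 5: The end.** Apply (23) to the form $\dot\theta+\dot A^{0,1}$ representing a tangent vector. The variation of the eigenvalue near $\xi$ is $\operatorname{tr}(\pi_0\dot\vartheta)$. Averaging over a fixed disc gives $d\xi=k_1+o(1)$. So $|d\xi|$ tends to a positive constant.

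Since $q$ is proper, $X$ is complete and $r$ is comparable to the distance at infinity. The fibres have constant area, so the volume growth is quadratic. A complete hyperkähler four-manifold with faster than quadratic curvature decay is ALE, ALF, ALG or ALH [CC]. Thus $X$ is ALG.

In a pointed limit $\mathbb C\times\mathbb T$, the function $\xi$ minus its value at the base point converges to a nonconstant harmonic function with bounded gradient. Such a function is affine, so the fibres converge to $\mathbb T$. This proves (a).

For (d), the holonomies of $R_w$ along the fibres are locally uniformly Lipschitz in $w$, by (b). So they converge along a subsequence. The projections $\pi_i$ become parallel, along $Y^\circ$ by (21) and along $X$ because $\nabla\pi_i=O(1/r)$. Each limit therefore splits into flat line bundles $\mathcal L_i(w)$.

Since $\nabla h\to0$, the coefficient $k_2$ converges to a parallel complex one-form on $\mathbb T$. It is an isomorphism from the tangent plane to $\mathbb C$, because $k_1$ vanishes along the fibres in the limit. The $w$-derivative of the connection on $R_w$ is given by the $k_2$ term of (23). Hence $w\mapsto\mathcal L_i(w)$ is locally an affine isomorphism with constant linear part. It extends to a finite covering $\tilde Y\to\hat{\mathbb T}$, which proves (d). ∎
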